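\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\def\CC{{\mathbb{C}}}
\def\LL{{\mathbb{L}}}
\def\Oc{{\mathcal{O}}}
\def\Ac{{\mathcal{A}}}
\def\cf{{\mathfrak{c}}}
\def\mf{{\mathfrak{m}}}
\def\Sf{{\mathfrak{S}}}
\def\Res{{\mathrm{Res}}}

\title{Severi varieties of plane curves are Cohen--Macaulay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\delta$-constant stratum of every reduced plane curve singularity is Cohen--Macaulay. This settles a conjecture which had been established for the singularities $A_{2k}$ by Givental, and for $E_6$ and $E_8$ by Cadman, Mond and van Straten. It follows that the variety of irreducible plane curves of given degree and geometric genus, and in particular the variety of implicit equations of rational plane curves, is Cohen--Macaulay at all of its points. We also determine the algebra generated by the coefficients of the resultant that implicitizes a polynomial curve of coprime degrees.
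\end{abstract}

\maketitle

\section{Introduction}\label{1}

A rational plane curve can be given by a parameterization or by an implicit equation, and one passes from the first to the second by computing a resultant. This computation carries a lot of information about singularities. Abhyankar's Taylor resultant gives the conductor of a polynomial curve \cite{Abh90}. Bus\'e and D'Andrea \cite{BD} showed that the invariant factors of the resultant matrices of a $\mu$-basis record the multiplicities of all the singular points, infinitely near ones included.

These results concern one curve at a time. In this article we let the curve move, and study the variety formed by all the implicit equations. The parameterizations of a given degree form a smooth variety, but their implicit equations do not, and the singularities of the second variety reflect those of the curves. The same happens in every genus. We work over $\CC$, and denote by $V_{d,g}$ the \emph{Severi variety}: the locally closed set of reduced and irreducible plane curves of degree $d$ and geometric genus $g$, with its reduced structure. The curves may have arbitrary singularities. This variety has dimension $3d+g-1$ and its general member is nodal \cite{AC,Zar}, and it is irreducible \cite{Har}. It fails to be normal already along the divisor of curves with a cusp.

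The local structure of $V_{d,g}$ is governed by the following object. Let $(C,P)$ be a reduced plane curve singularity, with local ring $\Oc_{C,P}$, normalization $\tilde\Oc_{C,P}$ and delta invariant $\delta_P=\dim\tilde\Oc_{C,P}/\Oc_{C,P}$. Let $B_P$ be the base of its miniversal deformation. The \emph{$\delta$-constant stratum}
$$\Sigma_P\subset B_P$$
is the reduced germ of those parameters for which the delta invariants of the singular points of the fiber add up to $\delta_P$. These are the deformations of the equation that come from deformations of the parameterization.

Teissier proved that $\Sigma_P$ has a smooth normalization \cite{Tei}, and Diaz and Harris determined its tangent cone \cite{DH}. It is smooth exactly when all the branches of $(C,P)$ are smooth. Fantechi, G\"ottsche and van Straten identified its multiplicity with the Euler number of a compactified Jacobian \cite{FGS}. For an irreducible singularity it is a Lagrangian subvariety of $B_P$, by work of Varchenko and Givental \cite{VG}.

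Much less is known about its local ring. For the singularity $A_{2k}$ the stratum is the open swallowtail, and Givental proved that it is Cohen--Macaulay \cite{Giv}. Cadman, Mond and van Straten \cite{CMS} obtained equations for $\Sigma_P$ from the intersection form, and used them to prove the same for $E_6$ and $E_8$. It has been conjectured that the property always holds; see \cite{CMS}. We are not aware of a proof for any other irreducible singularity. Our main result is that the conjecture is true, for any number of branches.

\begin{thm}\label{thm:main}
The $\delta$-constant stratum of every reduced plane curve singularity is Cohen--Macaulay.
\end{thm}

We will see in Section \ref{2} that it has the following global consequence.

\begin{thm}\label{thm:severi}
For all $d\geq1$ and $0\leq g\leq\binom{d-1}{2}$, the Severi variety $V_{d,g}$ is Cohen--Macaulay.
\end{thm}

A Cohen--Macaulay variety is determined by its normalization and by what happens in codimension one. Hence Theorem \ref{thm:main} also answers a basic question of elimination theory: which functions of a parameterization can be computed from the implicit equation by a polynomial formula? We state the answer for polynomial curves.

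\begin{thm}\label{thm:resultant}
Let $p,q\geq2$ be coprime, and let
$$x=t^p+a_1t^{p-1}+\cdots+a_p,\qquad y=t^q+b_1t^{q-1}+\cdots+b_q$$
have indeterminate coefficients. The algebra $\Ac\subset\CC[a,b]$ generated by the coefficients of $\Res_t(x(t)-X,y(t)-Y)$ is Cohen--Macaulay. A polynomial $\varphi\in\CC[a,b]$ belongs to $\Ac$ if and only if
\begin{itemize}
\item[\rm i)] $\varphi$ is invariant under the translations $t\mapsto t+c$, and
\item[\rm ii)] whenever $x'(\tau)=y'(\tau)=0$, the derivative of $\varphi$ at $(x,y)$ in the direction $\big(\frac{x'(t)}{t-\tau},\frac{y'(t)}{t-\tau}\big)$ is zero.
\end{itemize}
\end{thm}

The proof of Theorem \ref{thm:main} does not use equations for $\Sigma_P$. We consider polynomial curves for which $x=t^{p-n}u(t)$, where $u$ has degree $n$. The coefficients of their implicit equations generate the same algebra as the coefficients of the Puiseux series at infinity, and the latter are polynomials in $\kappa=1/p$. So we can treat $\kappa$ as a variable and let it tend to zero. The limit is a relative symmetric power of the open swallowtail, which is Cohen--Macaulay. A condition like ii) shows that nothing else appears in the limit, so the algebra is Cohen--Macaulay for large $p$. Finally, every $\delta$-constant stratum is, up to a smooth factor, a local singularity of one of these algebras.

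Several ingredients have precedents. The description of the open swallowtail by integrals is Givental's \cite{Giv}. Rings cut out by conditions like ii) occur as the quasi-invariants of Feigin and Veselov \cite{FV}, and in Ishikawa's theory of openings \cite{Ish}. The strategy of proving the Cohen--Macaulay property for generic values of a parameter by passing to a limit was used by Etingof and Rains \cite{ER} for algebras of generalized power sums.

\subsection*{Organization of the paper.}
Section \ref{2} collects the facts we need on $\delta$-constant strata and polynomial curves, and derives Theorem \ref{thm:severi} from Theorem \ref{thm:main}. The curves with $x=t^{p-n}u(t)$ are treated in Section \ref{3}, and Theorem \ref{thm:main} is proved in Section \ref{4}. Section \ref{5} contains the proof of Theorem \ref{thm:resultant}. In Section \ref{6} we show by an example that the main theorem does not extend to the other Severi strata.

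\section{Preliminary results and the Severi varieties}\label{2}

The tangent space of $B_P$ at the origin is $T^1_P=\Oc_{C,P}/J_P$, where $J_P$ is the Jacobian ideal. The conductor $\cf_P$ contains $J_P$, and $\dim\Oc_{C,P}/\cf_P=\delta_P$. We use the following standard facts, for which we refer to \cite{Tei}, \cite{DH} and \cite[Chapter II, \S\S 1, 2.6 and 2.7]{GLS}.
\begin{itemize}
\item[(A)] In a deformation of $(C,P)$, the sum of the delta invariants of a nearby fiber is at most $\delta_P$. The germ $\Sigma_P$ is irreducible, of codimension $\delta_P$ in $B_P$.
\item[(B)] If all the branches of $(C,P)$ are smooth, then $\Sigma_P$ is smooth, with tangent space $\cf_P/J_P$.
\item[(C)] (Openness of versality.) The miniversal deformation is a versal deformation of the multigerm of singular points of each nearby fiber.
\end{itemize}

By a \emph{family} we mean a flat family $(C_z)_{z\in Z}$ of reduced curves on a smooth surface, such that $Z$ is smooth and the union of the singular loci of the fibers is finite over $Z$. We write $\delta(C_z)$ for the sum of the delta invariants of $C_z$. Given $z\in Z$, we denote by $(Z^\delta,z)$ the reduced germ of the locus where this sum equals $\delta(C_z)$.

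There is a classifying map $\beta:(Z,z)\to\prod_QB_Q$, where $Q$ runs over the singular points of $C_z$. Its differential sends a first order variation of the equation to its classes in the spaces $T^1_Q$. By (A), we have $Z^\delta=\beta^{-1}(\prod_Q\Sigma_Q)$ as sets.

\begin{lem}\label{lem:product}
Let $P\in C_z$, and suppose that all the branches of $C_z$ at points $Q\neq P$ are smooth. If the map
$$T_zZ\longrightarrow T^1_P\oplus\bigoplus_{Q\neq P}\Oc_{C_z,Q}/\cf_Q$$
is surjective, then $(Z^\delta,z)$ is isomorphic to the product of $\Sigma_P$ with a smooth germ, and it has codimension $\delta(C_z)$ in $Z$.
\end{lem}

\begin{proof}
By (B), for $Q\neq P$ the stratum $\Sigma_Q$ is the zero fiber of a submersion $e_Q:B_Q\to\CC^{\delta_Q}$ whose differential has kernel $\cf_Q/J_Q$. The hypothesis says that $(\beta_P,(e_Q\circ\beta_Q)_{Q\neq P})$ is a submersion, and $Z^\delta$ is the preimage of $\Sigma_P\times\{0\}$.
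\end{proof}

We allow $P$ to be a smooth point here, in which case $Z^\delta$ is smooth. The next statement needs much less transversality, but it relies on the main theorem. It will not be used in the proof of that theorem.

\begin{prop}\label{prop:global}
Assume Theorem \ref{thm:main}. Suppose that $(Z^\delta,z)$ has codimension $\delta(C_z)$ in $Z$. Suppose also that, for $z'$ in a dense subset of $Z^\delta$, all the branches of $C_{z'}$ are smooth and $T_{z'}Z\to\bigoplus_Q\Oc_{C_{z'},Q}/\cf_Q$ is surjective. Then $(Z^\delta,z)$ is Cohen--Macaulay.
\end{prop}

\begin{proof}
Set $B=\prod_QB_Q$ and $\Sigma=\prod_Q\Sigma_Q$. The complex space $\beta^{-1}(\Sigma)$ is cut out in the Cohen--Macaulay germ $Z\times\Sigma$ by the $\dim B$ equations of the graph of $\beta$. By the first hypothesis they lower the dimension by $\dim B$. So they form a regular sequence, and $\beta^{-1}(\Sigma)$ is Cohen--Macaulay.

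Let $z'$ be as in the second hypothesis. By (B) and (C), the stratum $\Sigma$ is smooth at $\beta(z')$, with normal space $\bigoplus_Q\Oc_{C_{z'},Q}/\cf_Q$, and $\beta$ is transverse to it. Thus $\beta^{-1}(\Sigma)$ is generically smooth. Being Cohen--Macaulay, it is reduced, and so it coincides with $Z^\delta$.
\end{proof}

Let us show how Theorem \ref{thm:main} implies Theorem \ref{thm:severi}. Take for $Z$ the space of reduced and irreducible plane curves of degree $d$. At a curve of geometric genus $g$ we have $\delta=\binom{d-1}{2}-g$ and $Z^\delta=V_{d,g}$. By \cite{AC,Zar}, this locus has codimension $\delta$ and the nodal curves are dense in it. The nodes of an irreducible nodal curve of degree $d$ impose independent conditions on curves of degree $d$. Hence Proposition \ref{prop:global} applies.

\medskip

We now turn to polynomial curves. Fix coprime integers $p,q\geq2$, and give the variables $X,Y$ the weights $p,q$. The semigroup generated by $p$ and $q$ has
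$$\delta_0=\frac{(p-1)(q-1)}{2}$$
gaps, all of them smaller than $pq$. Let $\LL_0$ be the span of the monomials of weight less than $pq$, and set
$$\LL=Y^p-X^q+\LL_0,\qquad\dim\LL=pq-\delta_0.$$
For $F\in\LL$, the ring $A_F=\CC[X,Y]/(F)$ is filtered by the weight, with associated graded ring $\CC[t^p,t^q]$. In particular it is a domain. The leading forms of $F_X$ and $F_Y$ are nonzero multiples of $X^{q-1}$ and $Y^{p-1}$, so the singular locus is finite over $\LL$. Therefore the affine curves $\{F=0\}$ form a family. We write $\delta(F)$ for their total delta invariant.

Let $x,y\in\CC[t]$ be monic of degrees $p,q$. Put $\zeta=x^{1/p}=t+\cdots\in\CC((t^{-1}))$ and expand
\begin{equation}\label{eq:puiseux}
y=\sum_{j\geq0}c_j\zeta^{q-j},\qquad c_0=1.
\end{equation}
Up to sign, the resultant $\Res_t(x(t)-X,y(t)-Y)$ is the polynomial $F_{x,y}$ given by
\begin{equation}\label{eq:F}
F_{x,y}(\zeta^p,Y)=\prod_{\omega^p=1}\Big(Y-\sum_{j\geq0}c_j(\omega\zeta)^{q-j}\Big).
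\end{equation}

\begin{lem}\label{lem:poly}
\begin{itemize}
\item[\rm i)] We have $F_{x,y}\in\LL$. As functions of $(x,y)$, its coefficients generate the same $\CC$-algebra as $c_1,c_2,\ldots$
\item[\rm ii)] A polynomial $F\in\LL$ is of the form $F_{x,y}$ if and only if $\delta(F)=\delta_0$. In this case $A_F=\CC[x,y]$ has normalization $\CC[t]$, and $(x,y)$ is unique up to a translation of $t$.
\item[\rm iii)] Let $F=F_{x,y}$. The conductor of $A_F$ is $D\,\CC[t]$, for a polynomial $D$ of degree $2\delta_0$. Every polynomial of degree less than $pq$ which is congruent modulo $D$ to an element of $A_F$ can be written as $G(x,y)$ for a unique $G\in\LL_0$.
\end{itemize}
\end{lem}

\begin{proof}
i) By \eqref{eq:F}, the leading form of $F_{x,y}$ is $\prod_\omega(Y-\omega^q\zeta^q)=Y^p-X^q$, and its coefficients are polynomials in the $c_j$. Conversely, $\eta=\sum c_j\zeta^{-j}$ is a root of
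$$\zeta^{-pq}F_{x,y}(\zeta^p,\zeta^q\eta)=\eta^p-1+O(\zeta^{-1}).$$
As $1$ is a simple root of $\eta^p-1$, each $c_j$ is obtained recursively as a polynomial in the coefficients of $F_{x,y}$.

ii) If $F=F_{x,y}$, the map $A_F\to\CC[t]$ turns weights into degrees. So it is injective, with a cokernel of dimension $\delta_0$, and $\CC[t]$ is the normalization.

For any $F\in\LL$, the weight extends to a degree function on the fraction field of $A_F$, with associated graded ring $\CC[t,t^{-1}]$. The normalization $\tilde A$ has no element of negative degree, since the powers of such an element would be independent modulo $A_F$. If $\dim\tilde A/A_F=\delta_0$, its associated graded ring must therefore be $\CC[t]$. Then $\tilde A$ is a polynomial ring in any element with leading form $t$, and $X,Y$ become monic polynomials of degrees $p,q$. This element is unique up to an additive constant.

iii) A plane curve is Gorenstein, so the conductor has codimension $2\delta_0$ in $\CC[t]$. A polynomial congruent modulo $D$ to an element of $A_F$ lies in $A_F$. Finally, $\LL_0$ maps isomorphically onto the elements of $A_F$ of degree less than $pq$.
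\end{proof}

The polynomial $D$ is the Taylor resultant of \cite{Abh90}, whose decomposition into singular factors is given in \cite{BD}. Only its degree will matter here. Note that $pq-\deg D=p+q-1$.

\section{The case of curves with a point of high contact}\label{3}

In this section $n\geq1$ and $q\geq2$ are fixed. We set
$$u=t^n+u_1t^{n-1}+\cdots+u_n,\qquad y=t^q+y_1t^{q-1}+\cdots+y_{q-1}t.$$
For $p>n$ coprime to $q$, let $W_n$ be the image of the map
\begin{equation}\label{eq:model}
\CC^{n+q-1}\longrightarrow\LL,\qquad(u,y)\longmapsto F_{t^{p-n}u,\,y}.
\end{equation}
These curves have contact of order at least $p-n$ with the line $X=0$ at the origin. Our aim is the following result.

\begin{prop}\label{prop:model}
For all sufficiently large $p$ coprime to $q$, the map \eqref{eq:model} is finite, and $W_n$ is a Cohen--Macaulay variety of dimension $n+q-1$.
\end{prop}

We start with the algebra that will appear in the limit $p\to\infty$. Put $K=\CC[y_1,\ldots,y_{q-1}]$ and write $u=\prod_{i=1}^n(t-s_i)$, so that
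$$K[u_1,\ldots,u_n]=K[s_1,\ldots,s_n]^{\Sf_n}.$$
We grade these rings by $\deg s_i=1$ and $\deg u_j=\deg y_j=j$. Define
\begin{gather*}
R_0=\Big\{\varphi\in K[s_1,\ldots,s_n]^{\Sf_n}\ :\ y'(s_i)\text{ divides }\frac{\partial\varphi}{\partial s_i}\text{ for all }i\Big\},\\
I_k(s)=\int_0^s\sigma^ky'(\sigma)\,d\sigma\qquad(k\geq0).
\end{gather*}

\begin{lem}\label{lem:limit}
The $K$-algebra $R_0$ is generated by the sums $\sum_{i=1}^nI_k(s_i)$, $k\geq0$. It is a free module of finite rank over the polynomial ring
$$\Theta=K\Big[\sum_iy(s_i),\ \sum_iy(s_i)^2,\ \ldots,\ \sum_iy(s_i)^n\Big],$$
and $K[u_1,\ldots,u_n]$ is finite over $\Theta$.
\end{lem}

\begin{proof}
Consider the ring
$$T=\{\varphi\in K[s]\ :\ y'(s)\text{ divides }\varphi'(s)\}=K\oplus\bigoplus_{k\geq0}K\,I_k.$$
The polynomial $I_k$ has degree $q+k$ in $s$, with a nonzero constant as leading coefficient, and $I_0=y(s)$. Comparing degrees, we see that $T$ is free over $K[y(s)]$ with basis $1,I_1,\ldots,I_{q-1}$. We also see that $K[s]=T\oplus Ks\oplus\cdots\oplus Ks^{q-1}$.

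It follows from this splitting that the tensor power $T^{\otimes n}$ over $K$ is the set of all $\varphi\in K[s_1,\ldots,s_n]$ such that $y'(s_i)$ divides $\partial\varphi/\partial s_i$ for all $i$. Hence $R_0=(T^{\otimes n})^{\Sf_n}$.

In characteristic zero, the symmetric tensors are spanned by the products $\varphi(s_1)\cdots\varphi(s_n)$ with $\varphi\in T$. By Newton's identities, such a product is a polynomial in the sums $\sum_i\varphi(s_i)^j$. Since $\varphi^j\in T$, these sums are $K$-linear combinations of $1$ and the $\sum_iI_k(s_i)$. This proves the first assertion.

Both $T^{\otimes n}$ and $K[s_1,\ldots,s_n]$ are free of finite rank over $K[y(s_1),\ldots,y(s_n)]$, which is free of finite rank over $\Theta$. As $R_0$ is a graded direct summand of the $\Theta$-module $T^{\otimes n}$, it is free as well.
\end{proof}

\begin{exmp}
If $q=2$ and $v=s+y_1/2$, then $T=K[v^2,v^3]$. So $R_0$ is the coordinate ring of the product of a line with the $n$-th symmetric power of a cuspidal cubic. For general $q$, the spectrum of $T$ is the product of a line with an open swallowtail.
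\end{exmp}

Now we replace $1/p$ by a variable $\kappa$ of degree $0$. Set
$$\Lambda=\CC\big[\kappa,(1-n\kappa)^{-1}\big],\qquad S=\Lambda[u_1,\ldots,u_n,y_1,\ldots,y_{q-1}],$$
and
$$\zeta=t\,\exp\big(\kappa\log(u/t^n)\big)\in S((t^{-1})).$$
Formula \eqref{eq:puiseux} defines elements $c_j\in S$, homogeneous of degree $j$. For $\kappa=1/p$ we have $\zeta^p=t^{p-n}u$, so we recover the functions $c_j$ of Section \ref{2}.

\begin{lem}\label{lem:expansion}
For $1\leq j\leq q-1$ we have $c_j\equiv y_j\pmod\kappa$. For $k\geq0$ we have $c_{q+k}=\kappa\,d_k$, where $d_k\in S$ and
$$d_k\equiv\sum_{i=1}^nI_k(s_i)\pmod\kappa.$$
\end{lem}

\begin{proof}
Modulo $\kappa^2$ we have $t\equiv\zeta-\kappa\zeta\sum_i\log(1-s_i/\zeta)$. Therefore
$$y(t)\equiv y(\zeta)+\kappa\,\zeta y'(\zeta)\sum_{i=1}^n\sum_{j\geq1}\frac{s_i^j}{j}\,\zeta^{-j}\pmod{\kappa^2}.$$
Write $y=\sum_{l=1}^q\eta_lt^l$. For $k\geq0$, the coefficient of $\zeta^{-k}$ on the right is
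$$\kappa\sum_{i=1}^n\sum_{l=1}^q\frac{l\,\eta_l\,s_i^{l+k}}{l+k}=\kappa\sum_{i=1}^nI_k(s_i).\qedhere$$
\end{proof}

Thus the reduction modulo $\kappa$ of the algebra
$$R'=\Lambda[c_1,\ldots,c_{q-1},d_0,d_1,\ldots]\subset S$$
maps onto $R_0$. A priori, an element of $R'$ could be divisible by $\kappa$ in $S$ but not in $R'$, and then the flat limit of $R'$ would be larger than $R_0$. We exclude this by placing $R'$ in the kernel of a derivation.

We have
$$\frac{\zeta'}{\zeta}=\frac{h}{t\,u},\qquad\text{where}\quad h=(1-n\kappa)u+\kappa\,t\,u'=t^n+\sum_{j=1}^n(1-j\kappa)u_jt^{n-j}.$$
Consider the ring
$$S'=S[\tau]/\big(h(\tau),\,y'(\tau)\big).$$
Its two equations can be solved for $u_n$ and $y_{q-1}$, so $S'$ is a polynomial ring over $\Lambda$. In $S'[t]$, both $h$ and $y'$ are divisible by $t-\tau$. We define a $\Lambda$-linear derivation $V:S\to S'$ by the following identities, in which $V$ acts on coefficients:
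\begin{equation}\label{eq:V}
V(u)=\frac{h(t)}{t-\tau},\qquad V(y)=\kappa\,\frac{t\,y'(t)}{t-\tau}.
\end{equation}
This makes sense because the first polynomial has degree $n-1$, while the second has degree $q-1$ and no constant term. With $\deg\tau=1$, the derivation $V$ is homogeneous of degree $-1$. Hence
$$R=\ker V$$
is a graded $\Lambda$-subalgebra of $S$. The module $S/R$ embeds in $S'$, so it has no $\Lambda$-torsion. Consequently
\begin{equation}\label{eq:inj}
R/(\kappa-\kappa_0)R\longrightarrow S/(\kappa-\kappa_0)S\quad\text{is injective for every }\kappa_0\in\CC.
\end{equation}

\begin{lem}\label{lem:special}
We have $R'\subset R$. Reduction modulo $\kappa$ identifies $R/\kappa R$ with $R_0$, and $R'$ maps onto it.
\end{lem}

\begin{proof}
Extend $V$ coefficientwise to Laurent series in $t^{-1}$. By \eqref{eq:V},
$$V(\zeta)=\kappa\,\zeta\,\frac{V(u)}{u}=\frac{\kappa\,t}{t-\tau}\,\zeta',\qquad V(y)=\frac{\kappa\,t}{t-\tau}\,y'.$$
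So the operator $V-\frac{\kappa t}{t-\tau}\frac{d}{dt}$ kills both $\zeta$ and $y$. Applying it to \eqref{eq:puiseux} gives $\sum_jV(c_j)\zeta^{q-j}=0$. Thus $c_j\in R$ for all $j$. Since $S/R$ has no $\kappa$-torsion, also $d_k\in R$ for all $k$.

Modulo $\kappa$ we have $h=u$. For each $i$, the substitution $\tau\mapsto s_i$ therefore defines a homomorphism
$$S'/\kappa S'\longrightarrow K[s_1,\ldots,s_n]/(y'(s_i)).$$
It sends $V(y)$ to $0$, and $V(u)$ to $\prod_{j\neq i}(t-s_j)=-\partial u/\partial s_i$. Hence it sends $V(\varphi)$ to $-\partial\bar\varphi/\partial s_i$, where $\bar\varphi$ is the reduction of $\varphi\in S$ modulo $\kappa$. It follows that $\bar\varphi\in R_0$ whenever $\varphi\in R$.

Together with \eqref{eq:inj}, this gives $R/\kappa R\subset R_0$. By Lemmas \ref{lem:limit} and \ref{lem:expansion}, the image of $R'$ is already all of $R_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
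Choose homogeneous elements $\theta_1,\ldots,\theta_{n+q-1}$ of $R'$ lifting the variables of $\Theta$. Choose also homogeneous elements $e_1,\ldots,e_\rho$ of $R'$ lifting a basis of $R_0$ over $\Theta$. Regarding $\Lambda[\theta]$ as an abstract polynomial ring, we get a graded map
$$\psi:\bigoplus_{i=1}^\rho\Lambda[\theta]\,e_i\longrightarrow R,$$
whose image lies in $R'$. In each degree, it is a map of free $\Lambda$-modules of finite rank. By Lemma \ref{lem:special} it is bijective modulo $\kappa$. So it becomes bijective after localizing $\Lambda$ at the prime $(\kappa)$. In particular $\psi$ is injective.

We claim that $\psi$ becomes surjective after inverting a single $f\in\CC[\kappa]$ with $f(0)\neq0$. By Lemma \ref{lem:limit}, the ring $S/(\kappa,\theta)$ vanishes in all degrees larger than some $m$. The graded pieces of $S/(\theta)$ of degrees $m+1,\ldots,m+n+q$ are finitely generated $\Lambda$-modules that vanish modulo $\kappa$. So they are killed by some $f$ with $f(0)\neq0$. As $S$ is generated in degrees at most $n+q$, the ring $S_f/(\theta)$ vanishes in all degrees larger than $m$.

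Therefore $S_f$ is a finite $\Lambda_f[\theta]$-module, and so is its submodule $R_f$. The cokernel of $\psi_f$ is then finitely generated, and it vanishes after localization at $(\kappa)$. Replacing $f$ by a suitable multiple, we obtain the claim. In conclusion, $R_f=R'_f$ is free of finite rank over $\Lambda_f[\theta]$, and $S_f$ is finite over it.

Now let $p>n$ be coprime to $q$ and so large that $f(1/p)\neq0$. By \eqref{eq:inj}, the ring $R_f/(\kappa-1/p)$ is a subalgebra of $K[u_1,\ldots,u_n]$, and the latter is finite over it. This subalgebra is free over a polynomial ring in $n+q-1$ variables, so it is Cohen--Macaulay of that dimension. It is generated by the $c_j$, because $d_k=p\,c_{q+k}$ for $\kappa=1/p$. By Lemma \ref{lem:poly} i), it is the algebra generated by the components of the map \eqref{eq:model}. Hence this map is finite, its image $W_n$ is closed, and our subalgebra is the coordinate ring of $W_n$.
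\end{proof}

\section{Proof of the main theorem}\label{4}

Let $(C,P)$ be a singular reduced plane curve germ with $r$ branches. We will find a point of some $W_n$ at which this variety is the product of $\Sigma_P$ with a smooth germ.

Write $\tilde\Oc_{C,P}=\bigoplus_{i=1}^r\CC\{t_i\}$. Let $\xi=(\xi_i)$ and $\eta=(\eta_i)$ be generators of the maximal ideal $\mf$ of $\Oc_{C,P}$. Choose $N\geq1$ such that
\begin{equation}\label{eq:N}
\bigoplus_{i=1}^rt_i^N\CC\{t_i\}\ \subset\ \mf^2\cap J_P.
\end{equation}
This is possible because $\mf^2\cap J_P$ contains a power of $\mf$, and $\Oc_{C,P}$ has a nonzero conductor on each branch. Set
$$n=rN,\qquad q=n+3.$$
These numbers depend only on the singularity. We then fix $p>n$, coprime to $q$ and large enough for Proposition \ref{prop:model} to hold.

Pick distinct nonzero numbers $\tau_1,\ldots,\tau_r$, and put $E=\prod_i(t-\tau_i)^N$, a polynomial of degree $n$.

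\begin{lem}\label{lem:curve}
There exist $u$ and $y$ as in Section \ref{3} such that the curve $C_0$ parameterized by $x=t^{p-n}u$ and $y$ has the following properties:
\begin{itemize}
\item[\rm i)] the preimage of the point $(1,1)$ is $\{\tau_1,\ldots,\tau_r\}$, and the germ of $C_0$ at this point is isomorphic to $(C,P)$;
\item[\rm ii)] all the branches of $C_0$ at its other points are smooth;
\item[\rm iii)] the origin is a smooth point of $C_0$, and $y'(0)\neq0$.
\end{itemize}
\end{lem}

\begin{proof}
As $t$ is invertible modulo $E$, there are a monic polynomial $u$ of degree $n$ and a monic polynomial $y^0$ of degree $q$, with $y^0(0)=0$, such that for all $i$
$$t^{p-n}u\equiv1+\xi_i(t-\tau_i),\qquad y^0\equiv1+\eta_i(t-\tau_i)\pmod{(t-\tau_i)^N}.$$
Set $y=y^0+tE\,(\lambda_0+\lambda_1t)$. This polynomial satisfies the same conditions as $y^0$.

For $t_0\notin\{\tau_1,\ldots,\tau_r\}$, the value $y'(t_0)$ is a nonconstant affine function of $(\lambda_0,\lambda_1)$, and so is $y(t_0)$ if $t_0\neq0$. Hence a general choice of $(\lambda_0,\lambda_1)$ gives
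\begin{itemize}
\item $y\neq1$ at the roots of $x-1$ other than the $\tau_i$;
\item $y'\neq0$ at $0$ and at the roots of $x'$ other than the $\tau_i$;
\item $y\neq0$ at the nonzero roots of $x$.
\end{itemize}
This yields ii), iii) and the first part of i).

With $t_i=t-\tau_i$, the local ring of $C_0$ at $(1,1)$ is the analytic subalgebra of $\bigoplus_i\CC\{t_i\}$ generated by $x-1$ and $y-1$. By \eqref{eq:N}, these elements differ from $\xi$ and $\eta$ by elements of $\mf^2$. So they generate $\Oc_{C,P}$.
\end{proof}

From now on we identify $P$ with the point $(1,1)$ of $C_0$. Let $F_0\in W_n$ be the equation of $C_0$, let $A=A_{F_0}\subset\CC[t]$, and let $D$ generate the conductor. Consider the affine subspace
$$Z=\{F\in\LL\ :\ Y^{p-n}\text{ divides }F(0,Y)\}.$$
It has codimension $p-n$ in $\LL$. It contains $W_n$, because $F_{x,y}(0,Y)$ is the product of the $Y-y(t_0)$ over the roots $t_0$ of $x$, counted with multiplicity.

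\begin{lem}\label{lem:onto}
The map $T_{F_0}Z\to T^1_P\oplus\bigoplus_{Q\neq P}\Oc_{C_0,Q}/\cf_Q$ is surjective.
\end{lem}

\begin{proof}
By \eqref{eq:N}, the target is a quotient of $A/DE\,\CC[t]$. So, given $a\in A$, it is enough to find $G\in\LL_0$ such that $Y^{p-n}$ divides $G(0,Y)$ and $G(x,y)\equiv a\pmod{DE}$.

The origin is a smooth point of $C_0$, so $D(0)\neq0$, and $t$ is coprime to $DE$. By the Chinese remainder theorem there is $a^*\in\CC[t]$ with
$$a^*\equiv a\pmod{DE},\qquad a^*\equiv0\pmod{t^{p-n}},$$
and
$$\deg a^*<\deg(DE\,t^{p-n})=2\delta_0+p\leq pq.$$
Lemma \ref{lem:poly} iii) gives $a^*=G(x,y)$ with $G\in\LL_0$. As $t^{p-n}$ divides both $a^*$ and $x$, it divides $G(0,y(t))$. Since $y$ has a simple zero at $t=0$, we conclude that $Y^{p-n}$ divides $G(0,Y)$.
\end{proof}

We can now finish the proof of Theorem \ref{thm:main}. By Lemmas \ref{lem:product}, \ref{lem:curve} and \ref{lem:onto}, the germ $(Z^\delta,F_0)$ is the product of $\Sigma_P$ with a smooth germ. In particular it is irreducible, by (A). Since $\delta(F_0)=\delta_0$, its dimension is
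$$\dim Z-\delta_0=(pq-\delta_0)-(p-n)-\delta_0=n+q-1.$$
By Lemma \ref{lem:poly} ii), it contains the germ $(W_n,F_0)$, which has the same dimension. Both germs are reduced, so they are equal:
$$(W_n,F_0)\simeq\Sigma_P\times(\CC^k,0)\qquad\text{for some }k\geq0.$$
The left hand side is Cohen--Macaulay by Proposition \ref{prop:model}. Therefore so is $\Sigma_P$. \qed

\begin{rem}
It follows that the multiplicity of $\Sigma_P$ is a colength: it is the dimension of the quotient of the local ring of $\Sigma_P$ by $\dim\Sigma_P$ general linear forms. For the singularity $Y^p=X^q$ with $p,q$ coprime, this number is $\frac{1}{p+q}\binom{p+q}{p}$ by \cite{FGS}.
\end{rem}

\section{The coefficients of the implicit equation}\label{5}

In this section we prove Theorem \ref{thm:resultant}. Let $M\simeq\CC^{p+q-1}$ be the space of pairs $(x,y)$ with $a_1=0$. It is a slice for the translations of $t$, so we can identify $\CC[M]$ with the ring of polynomials that satisfy condition i). This ring contains $\Ac$.

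The map $\nu:M\to\LL$, $(x,y)\mapsto F_{x,y}$, is weighted homogeneous. It is injective by Lemma \ref{lem:poly} ii). In particular its fiber over $Y^p-X^q$ is the origin, so $\nu$ is finite. Thus $\Ac$ is the coordinate ring of the closed subvariety
$$W=\nu(M)=\{F\in\LL\ :\ \delta(F)=\delta_0\},$$
and $M$ is the normalization of $W$. The codimension of $W$ is $pq-\delta_0-(p+q-1)=\delta_0$.

Let $H\subset M$ be the irreducible hypersurface where $x'$ and $y'$ have a common root. Outside $H$, all the branches of the curve are smooth. Moreover $\LL_0\to A_F/D\,\CC[t]$ is surjective, by division with remainder and Lemma \ref{lem:poly} iii). Hence Proposition \ref{prop:global} shows that $\Ac$ is Cohen--Macaulay, and Lemma \ref{lem:product} shows that $W$ is smooth outside $\nu(H)$.

Next we describe $W$ at a general point of $\nu(H)$. The corresponding curve has exactly one singular branch, which is an ordinary cusp, and no other branch passes through this cusp. Indeed, these conditions are open on $H$, so it suffices to give an example, up to translation. We may assume $p<q$. For $(p,q)=(2,3)$ take $(t^2,t^3)$. Otherwise take $x=t^2x_1(t)$ with $x_1(0)\neq0$, and $y=t^q+\lambda t^3$ with $\lambda$ general.

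Let $\tau$ be the parameter of the cusp. There the conductor is $(t-\tau)^2\CC\{t-\tau\}$, and the Jacobian ideal is $(t-\tau)^3\CC\{t-\tau\}$. The map $\LL_0\to A_F/(t-\tau)D\,\CC[t]$ is again surjective, so Lemma \ref{lem:product} applies. The $\delta$-constant stratum of an ordinary cusp is the discriminant of a cubic, which is itself an ordinary cusp. Therefore, in suitable local coordinates, $\nu$ is the map
$$(v,w_1,\ldots,w_{p+q-2})\longmapsto(v^2,v^3,w_1,\ldots,w_{p+q-2}).$$
Near such a point, a function on $M$ descends to $W$ if and only if its differential vanishes on $\ker d\nu$ along $H=\{v=0\}$.

This kernel is a line, and we can identify it. Let $\dot F\in\LL_0$ be the derivative of $F_{x,y}$ in the direction $(x',y')/(t-\tau)$, where $x'(\tau)=y'(\tau)=0$. Differentiating the identity $F_{x,y}(x,y)=0$ gives
$$\dot F(x,y)=-\frac{F_X(x,y)\,x'+F_Y(x,y)\,y'}{t-\tau}=0,$$
so $\dot F=0$. This proves that condition ii) is necessary. The direction $(x',y')/(t-\tau)$ is not proportional to the direction $(x',y')$ of the translations. Hence it spans $\ker d\nu$ at a general point of $H$.

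Finally, suppose that $\varphi\in\CC[M]$ satisfies ii). We have just seen that its class in $\CC[M]/\Ac$ vanishes outside a subset of codimension at least two in $W$. But $\Ac$ and $\CC[M]$ are maximal Cohen--Macaulay $\Ac$-modules. By the depth lemma, every associated prime of $\CC[M]/\Ac$ has height at most one. So the class of $\varphi$ is zero, and $\varphi\in\Ac$. \qed

\section{On the other Severi strata}\label{6}

For $1\leq k\leq\delta_P$, the \emph{Severi stratum} $\Sigma_P(k)\subset B_P$ is the reduced locus where the total delta invariant of the fiber is at least $k$; see \cite{CMS}. The first one is the discriminant, which is a hypersurface, and the last one is $\Sigma_P$. So both are Cohen--Macaulay. The following elementary example shows that the intermediate strata need not be.

\begin{exmp}
A miniversal deformation of the ordinary triple point is
$$XY(s-X-Y)+\alpha X+\beta Y+\gamma.$$
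These cubics meet the line at infinity at three distinct points. Such a cubic has total delta invariant at least $2$ exactly when it is reducible, that is, when it contains a line parallel to $X=0$, to $Y=0$ or to $X+Y=0$. Hence $\Sigma_P(2)$ is the union of the three smooth surfaces
$$\Pi_1=\{\beta=\gamma=0\},\qquad\Pi_2=\{\alpha=\gamma=0\},\qquad\Pi_3=\{\alpha=\beta,\ \gamma=-\alpha s\}.$$
The union $\Pi=\Pi_1\cup\Pi_2$ is the complete intersection $\{\gamma=\alpha\beta=0\}$. If $\Sigma_P(2)$ were Cohen--Macaulay, the exact sequence
$$0\to\Oc_{\Sigma_P(2)}\to\Oc_\Pi\oplus\Oc_{\Pi_3}\to\Oc_{\Pi\cap\Pi_3}\to0$$
would force $\Oc_{\Pi\cap\Pi_3}$ to have positive depth at the origin. But this ring is $\CC\{\alpha,s\}/(\alpha^2,\alpha s)$, which has depth zero.
\end{exmp}

The family of all plane quartics is versal at an ordinary triple point. So the closure of $V_{4,1}$ is not Cohen--Macaulay at an irreducible quartic with such a point. This shows that Theorem \ref{thm:severi} does not extend to the closure of $V_{d,g}$, where the geometric genus drops.

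\end{document}
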